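# A Polynomial Turing Kernel for Undirected Paths

Claude

*Autonomous unpublished manuscript*

**Abstract.** The class WK[1] of Hermelin, Kratsch, Sołtys, Wahlström and Wu provides evidence against polynomial Turing kernels. Its complete problems include the multicolored path and cycle problems, but the uncolored problems PATH($k$) and CYCLE($k$) were left unclassified.

We prove that PATH($k$) has a polynomial Turing kernel on all undirected graphs. Such kernels were previously known only for restricted graph classes. The same holds for finding a cycle, or a path between two given vertices, of length at least $k$. None of these problems is therefore WK[1]-hard, unless all of WK[1] has polynomial Turing kernels. In contrast, a recent reduction for directed paths implies that finding a cycle of length exactly $k$ is WK[1]-complete.

## 1 Introduction

A kernel for a parameterized problem is a polynomial-time algorithm that replaces an instance by an equivalent one whose size depends only on the parameter. The framework of Bodlaender *et al.* [1] and Fortnow and Santhanam [7] rules out kernels of polynomial size for many problems, unless NP ⊆ coNP/poly. The standard example is PATH($k$), which asks for a simple path on $k$ vertices in an undirected graph. The framework does not apply to *Turing kernels*, which may put many small questions to an oracle.

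Hermelin *et al.* [8] developed a completeness theory for this stronger form of preprocessing. They defined a hierarchy
$$\mathrm{MK}[1]\subseteq \mathrm{WK}[1]\subseteq \mathrm{MK}[2]\subseteq\cdots,$$
conjectured that WK[1]-hard problems have no polynomial Turing kernels, and proved a range of problems complete for WK[1]. Their Theorem 7 does so for the multicolored path and cycle problems. The first open question of their paper is whether the uncolored problems PATH($k$) and CYCLE($k$) are hard as well.

Later work has approached this question from both sides. Jansen [9] gave polynomial Turing kernels for long paths and cycles in planar, bounded-degree, claw-free and $K_{3,t}$-minor-free graphs. Jansen, Pilipczuk and Wrochna [11] treated PATH($k$) in graphs excluding a fixed topological minor, also in the presence of a small modulator, and called the general case arguably the main open problem on Turing kernels. On the other side, Jansen and Marx [10] took the nonexistence of such a kernel as a working assumption. Recently, Koana and Kumabe [12] and E S, Lokshtanov, Saurabh and Xue [6] gave reductions from clique problems to *directed* paths, which show the directed problem to be WK[1]-hard. To our knowledge, the undirected case has remained open.

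We complete the classification as follows.

- PATH($k$) has a polynomial Turing kernel on general undirected graphs. Thus the completeness theorem of [8] cannot be extended to it unless the conjecture of [8] fails, and the working assumption of [10] is false.
- LONG CYCLE($k$) and LONG $(s,t)$-PATH($k$), which ask for length at least $k$, also have polynomial Turing kernels.
- CYCLE($k$), which asks for length exactly $k$, is WK[1]-complete. This is a short consequence of [12].

The kernels rest on a sparsification theorem. A vertex set with few neighbors and no long path contains $k^{O(1)}$ vertices that suffice for a longest path, whatever the rest of the graph is. We prove this by describing each vertex of the optimal path with $O(\log k)$ bits.

To do so, we alternately split the graph along separators of order two and delete longest cycles. This takes $O(\log k)$ rounds. A piece used by the optimal path is identified by two of its neighbors and by its rank among the pieces that join them. Spending $\log k$ bits in every round would give only a quasi-polynomial bound, and two further arguments remove this loss. First, when the circumference drops by a factor $K$, all but three of the new neighbors of a piece come from a common set of $K^{O(1)}$ vertices. Second, a piece that the path crosses many times can be identified while skipping many rounds.

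Several ingredients come from earlier work. The deletion of irrelevant vertices from a medium-sized set with small boundary, and the analysis by traverses, follow [11]. Tutte's decomposition [13] was used for this problem in [9]. Selecting components for each pair of attachments goes back to [2], and reversing part of a path is the classical exchange of [4]. The algorithm of [6] also fixes a canonical solution and re-pairs its excursions, and it bounds the attachments of a block by the detour argument that we use in Lemma 8. We claim no novelty for the elementary Lemmas 1, 2 and 5.

Section 2 collects definitions and facts on long cycles. Section 3 states the main theorem and reduces it to the sparsification theorem. Section 4 builds the decomposition, and Section 5 constructs the descriptions. Section 6 treats cycles of exact length, and Section 7 lists open problems.

## 2 Preliminaries

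Graphs are finite, simple and, unless stated otherwise, undirected. The length of a path or cycle is its number of edges, and $\lambda(H)$ is the length of a longest cycle of $H$. We write $N_H(R)$ for the set of vertices outside $R$ with a neighbor in $R$, and drop the subscript for the input graph $G$. Components are identified with their vertex sets. An *ear* of a cycle $C$ is a path of length at least 2 that meets $C$ exactly in its two ends. Logarithms are binary. The problems are defined in Appendix A.

**Definition 1.** *A* polynomial Turing kernel *decides instances $(x,k)$ of a parameterized problem in polynomial time, using oracle queries of size $k^{O(1)}$. The class of problems that have one is* Turing-PK.

**Definition 2.** *A* polynomial parametric transformation (PPT) *is a polynomial-time many-one reduction that increases the parameter at most polynomially.*

Turing-PK is closed under PPTs [8, Lemma 1]. The class WK[1] consists of the problems with a PPT to CLIQUE($k\log n$) [8, Theorem 3]. We use three known facts, of which the first follows from Menger's theorem.

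**Fact 1.** *Two disjoint paths from $\{a,b\}$ to a cycle of length at least $\mu$ extend, along the longer arc, to an $a$–$b$ path of length at least $\mu/2$. In a 2-connected graph with such a cycle, any two vertices are therefore joined by a path of length at least $\mu/2$.*

**Fact 2 (Dirac [5]).** *A 2-connected graph with a path of length $\ell$ has a cycle of length at least $\sqrt{\ell}$.*

**Fact 3 (Bondy and Locke [3]).** *A 3-connected graph with a path of length $\ell$ has a cycle of length at least $2\ell/5$.*

**Lemma 1.** *If $C$ is a longest cycle of a 3-connected graph $H$, then every cycle $Z$ disjoint from $C$ has length at most $\lambda(H)/2$.*

*Proof.* Take three disjoint $C$–$Z$ paths. For each two of them, form a cycle using the arcs of $C$ and $Z$ that contain the ends of the third. Every edge of $C\cup Z$ lies on two of these three cycles, so $3|C|\ge 2|C|+2|Z|$. □

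**Lemma 2.** *Let $H$ be 3-connected with $\lambda(H)\le K\mu$. A cycle $C$ of $H$ has at most $(5K)^4$ pairwise disjoint ears of length at least $\mu/2$.*

*Proof.* Take $N$ such ears. After deleting an edge of $C$, their ends define intervals with distinct endpoints. Either $\sqrt N$ of the intervals are pairwise disjoint, or $\sqrt N$ have a common point.

In the first case, a path along $C$ can take all the corresponding ears as detours. In the second, the Erdős–Szekeres theorem gives $N^{1/4}$ intervals whose right ends are monotone in their left ends. A path then zigzags through their ears, moving along $C$ alternately between right ends and between left ends. By Fact 3, no path contains more than $5K$ of the ears. □

## 3 The Turing Kernel

Our main result is the following.

**Theorem 1.** PATH($k$), LONG CYCLE($k$) *and* LONG $(s,t)$-PATH($k$) *have polynomial Turing kernels. In each case the queries are instances of the problem itself.*

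**Corollary 1.** *None of these problems is* WK[1]*-hard, unless* WK[1] ⊆ Turing-PK.

We derive Theorem 1 from a sparsification theorem. Call positive rational edge weights *generic* if distinct edge sets have distinct total weights.

**Theorem 2.** *There are a constant $c$ and a polynomial-time algorithm with an* NP *oracle that have the following property. Let $G$ have generic edge weights and let $k\ge2$. Let $U\subseteq V(G)$ be a nonempty set such that $|N(U)|\le k$ and $G[U]$ has no path on $k$ vertices. Given $k$ in unary, $U$, and the weighted edges incident with $U$, the algorithm returns a set $X\subseteq U$ with $|X|\le k^c$. For all $s,t\notin U$, the heaviest $s$–$t$ path of $G$, if there is one, avoids $U\setminus X$.*

### 3.1 From Sparsification to the Kernel

*Proof of Theorem 1.* For PATH($k$), add two vertices $s,t$ adjacent to all old vertices and ask for an $s$–$t$ path of length at least $k+1$. For LONG CYCLE($k$), where we may assume $k\ge3$, ask for each edge $st$ whether there is an $s$–$t$ path of length at least $k-1$. It thus suffices to treat LONG $(s,t)$-PATH($k$) with $k\ge2$. Put $\kappa=4k^2+3$ and $\theta=\lceil\kappa^c\rceil$, and repeat the following round.

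Add the edge $st$ if it is missing, and keep only the block that contains it. This preserves the answer. If at most $\theta+2$ vertices remain, ask the oracle and stop. Otherwise $G$ is 2-connected. By Facts 1 and 2, we may answer yes whenever $G$ has a path on $\kappa-2$ vertices.

Compute a depth-first search forest of $G-\{s,t\}$, and answer yes if a root-to-leaf path has at least $\kappa-2$ vertices. Otherwise join the roots to a dummy node, and take a lowest node with more than $\theta$ proper descendants. Some union $U$ of subtrees of its children satisfies $\theta<|U|\le2\theta+1$. Every neighbor of $U$ is $s$, $t$, or a common ancestor of these subtrees, so $|N(U)|\le\kappa$. Ask the oracle whether $G[U]$ has a path on $\kappa$ vertices, and answer yes if it does.

Otherwise number the edges, beginning with those incident with $U$, and give the $i$th edge weight $1+2^{-i}$. These weights are generic, and the heaviest $s$–$t$ path is a longest one. Apply Theorem 2 with parameter $\kappa$, and delete the nonempty set $U\setminus X$. This preserves the answer.

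There are at most $|V(G)|$ rounds. The input to Theorem 2 has size $k^{O(1)}$, hence so do all queries. The three problems are NP-complete, so each query can be rewritten as an instance of any of them with size and parameter $k^{O(1)}$. □

### 3.2 Traverses and Descriptions

Until the end of Section 5, fix $G$, $U$ and $k$ as in Theorem 2. Put $B=N(U)$, and let $P$ be the heaviest $s$–$t$ path for some $s,t\notin U$.

A *traverse* of a set $R\subseteq U$ is a subpath of $P$, of length at least 2, whose inner vertices lie in $R$ and whose ends do not. Directing $P$ from $s$ to $t$ gives it a *first* and a *last* end. Let $\tau(R)$ be the number of traverses of $R$. A vertex is an end of at most two of them. We have $\tau(U)\le k$, and hence $|V(P)\cap U|\le k^2$.

A subset of $U$ is *free* if it is disjoint from $P$. Let $\operatorname{val}(x,y;R)$ be the largest weight of an $x$–$y$ path of length at least 2 with all inner vertices in $R$, or 0 if there is none.

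**Lemma 3.** *Let $Q$ be a traverse of $R$ from $x$ to $y$.*

*(a) No free set $R_1$ has $\operatorname{val}(x,y;R_1)\ge\operatorname{val}(x,y;R)$.*

*(b) Let $R$ be connected, and let $Q'$ be another traverse of $R$, from $x'$ to $y'$. There are no disjoint free sets $R_1,R_2$ with*
$$\operatorname{val}(x,x';R_1)\ge\operatorname{val}(x,x';R)\quad\text{and}\quad \operatorname{val}(y,y';R_2)\ge\operatorname{val}(y,y';R).$$

*Proof.* In each case we would obtain an $s$–$t$ path different from $P$ and at least as heavy, which genericity excludes. For (a), replace $Q$ by a path through $R_1$.

For (b), let $Q$ precede $Q'$, and take a shortest path in $G[R]$ between their interiors. Together with the initial parts of $Q$ and $Q'$ it forms an $x$–$x'$ path. Together with their final parts it forms a $y$–$y'$ path. Hence $\operatorname{val}(x,x';R)+\operatorname{val}(y,y';R)$ is at least the total weight of $Q$ and $Q'$. Now follow $P$ from $s$ to $x$, cross $R_1$ to $x'$, follow $P$ backwards to $y$, cross $R_2$ to $y'$, and continue to $t$. □

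We prove Theorem 2 by constructing a *decoder*. This is a polynomial-time algorithm with an NP oracle that receives the input of Theorem 2 and a bit string, but does not see $P$. An object can be *described* with $r$ bits if some string of at most $r$ bits makes the decoder produce it.

We will show that every vertex of $P$ in $U$ can be described with $O(\log k)$ bits. Running the decoder on all strings of this length then gives $X$. The objects defined below without reference to $P$, such as longest cycles, smallest separators and heaviest paths, can all be computed with an NP oracle. We break ties by a fixed rule, so the decoder knows them.

**Lemma 4.** *Suppose that the decoder knows a set $X_0$ of $k^{O(1)}$ vertices.*

*(a) Suppose that it knows a family of subsets of $U$ in which each vertex lies in $k^{O(1)}$ members. A member $R$ that has a traverse with both ends in $X_0$ can be described with $O(\log k)$ further bits.*

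*(b) Suppose that it knows a set $R$ with $\tau(R)\le6$ whose traverses have all their ends in $X_0$. Every vertex of $P$ in $R$ can be described with $O(\log k)$ further bits.*

*Proof.* For (a), give the two ends $x,y$ and the position of $R$ when the family is sorted by decreasing $\operatorname{val}(x,y;\cdot)$. By Lemma 3(a), all earlier members meet $P$, and only $k^{O(1)}$ members do so.

For (b), give the ends of all traverses. The traverses form the heaviest system of paths with these ends and with disjoint nonempty interiors in $R$, since a heavier system could replace them. The decoder computes this system, and we give the position of the vertex in it. □

## 4 Decomposing the Graph

In this section we divide $U$ into a hierarchy of logarithmic depth. Section 4.1 splits a graph along small separators, and Section 4.2 iterates the construction. Section 4.3 controls the boundaries of the resulting pieces.

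### 4.1 Separators of Order Two

We use a rooted form of Tutte's decomposition of a graph $F$. Its *nodes* are connected vertex sets $D$ whose boundary $\partial D=N_F(D)$ has at most two vertices. The roots are the components of $F$. The *bag* $\beta(D)$ is defined as follows.

- If $\partial D=\emptyset$, it is a single vertex of $D$.
- If $|\partial D|=1$, it consists of this vertex and one of its neighbors in $D$.
- If $|\partial D|=2$, it is a smallest set $\beta$ with $\partial D\subsetneq\beta\subseteq D\cup\partial D$ such that every component of $F[D\setminus\beta]$ has at most two neighbors in $F$.

The children of $D$ are the components of $F[D\setminus\beta(D)]$. The *own vertices* of $D$ are those in $\beta(D)\setminus\partial D$. The *torso* $A_D$ is obtained from $F[\beta(D)]$ by making $\partial D$, and the boundary of each child, a clique.

Each vertex of $F$ is an own vertex of exactly one node, and $\partial D$ consists of own vertices of proper ancestors of $D$. Incomparable nodes are disjoint and non-adjacent. Since $D$ is connected, the boundary of each child contains an own vertex of $D$.

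**Lemma 5.** *(a) Either $A_D$ has at most three vertices and $D$ has one own vertex, or $A_D$ is 3-connected and $|\partial D|=2$.*

*(b) $F$ contains a subdivision of $A_D$ with branch vertices $\beta(D)$. The edge on $\partial D$, if present, is routed outside $D$. Every other edge is an edge of $F$ or is routed through a child of $D$ whose boundary is that edge.*

*Proof.* Both parts are clear if $|\partial D|\le1$, so let $|\partial D|=2$. Each vertex of $\partial D$ is adjacent in $A_D$ to an own vertex, as a shortest path through $D$ to the own vertices shows. In particular, $A_D$ is a triangle if it has three vertices.

Suppose that $A_D$ is larger and not 3-connected. Write $\beta(D)=\beta_1\cup\beta_2$, where $|\beta_1\cap\beta_2|\le2$ and the sets $\beta_1\setminus\beta_2$ and $\beta_2\setminus\beta_1$ are nonempty and non-adjacent in $A_D$. We may assume that the clique $\partial D$ lies in $\beta_1$. By the previous paragraph, $\beta_1\ne\partial D$.

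A component of $F[D\setminus\beta_1]$ is either a child of $D$, or consists of vertices of $\beta_2\setminus\beta_1$ and of children adjacent to them. The boundaries of those children are cliques of $A_D$, so they lie in $\beta_2$. A component of the second kind thus has all its neighbors in $\beta_1\cap\beta_2$. Hence $\beta_1$ is a smaller bag, a contradiction.

For (b), only the edge on $\partial D$ needs an argument. We use induction from the root. Let $D_0$ be the parent of $D$. If $|\partial D_0|\le1$, then $\partial D$ is an edge of $F$. Otherwise $A_{D_0}$ is 2-connected, so it joins the two vertices of $\partial D$ by a path that avoids the edge between them. In the subdivision of $A_{D_0}$, this path avoids $D$. □

For $\mu\ge4$, call $D$ *$\mu$-big* if $A_D$ is 3-connected and $A_D-\partial D$ has a cycle of length at least $\mu$.

**Lemma 6.** *If all paths of $F$ have length at most $p$, then every root-to-leaf path of the decomposition has at most $p^2+1$ nodes, and at most $4p/\mu$ of them are $\mu$-big.*

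*Proof.* For $u\in\partial D$, let $\ell(D,u)\in[1,p]$ be the largest length of a path that starts at $u$ and continues inside $D$. Let $\ell_{\min}(D)$ and $\ell_{\max}(D)$ be the extreme values over $u\in\partial D$. For a child $D'$ of a non-root node $D$ and a vertex $u\in\partial D$, we have the following.

- If $u\in\partial D'$, then $\ell(D,u)\ge\ell(D',u)$.
- If $u\notin\partial D'$, then a shortest path from $u$ through $D$ to $D'$ gives $\ell(D,u)>\ell(D',u')$ for some $u'\in\partial D'\setminus\partial D$.
- If $\partial D=\{u\}$ and $\partial D'=\{u,u'\}$, then the edge $uu'$ gives $\ell(D,u)>\ell(D',u')$.

If the two boundaries are disjoint, then $\ell_{\min}$ decreases strictly from $D$ to $D'$. Otherwise neither $\ell_{\min}$ nor $\ell_{\max}$ increases, and one of them decreases. So the pair $(\ell_{\min},\ell_{\max})$ decreases lexicographically, which proves the first bound.

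Let $D$ be $\mu$-big with $\partial D=\{u,v\}$. By Fact 1, the 2-connected graph $A_D-v$ joins $u$ to any own vertex $u'$ by a path of length at least $\mu/2$. Hence $\ell_{\min}(D)\ge\mu/2$.

Given a child $D'$, choose $u'\in\partial D'$. The path can use the edge on $\partial D'$ only as its last edge, and in that case we drop this edge. Lemma 5(b) turns the result into a path from $u$ to $\partial D'$ inside $(D\setminus D')\cup\{u\}$, of length at least $\mu/2-1\ge\mu/4$. Thus $\ell_{\min}(D)\ge\ell_{\min}(D')+\mu/4$, which proves the second bound. □

### 4.2 Atoms

We define a rooted tree of graphs $H$, called *atoms*, each with a boundary $\partial H$. The root $H_0$ is obtained from $G[U]$ by adding three new vertices adjacent to all other vertices. These three form $\partial H_0$.

For a 3-connected atom $H$, fix a longest cycle $C_H$ and put $W(H)=V(C_H)\cup\partial H$. The children of $H$ are the torsos $A_D$ in the decomposition of $H-W(H)$, with $\partial A_D=\partial D$. An atom with at most three vertices has $W(H)=V(H)$ and no children.

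An atom $H$ *owns* the vertices in $V(H)\setminus\partial H$. The atoms that own a vertex $u\in U$ form a path $H_0,H_1,\dots,H_m$ in the tree, with $u\in W(H_m)$. We call it the *chain* of $u$.

We have $\lambda(H_0)\le3k$. By Lemmas 1 and 5(b), a 3-connected child has at most half the circumference of its parent. Hence $m=O(\log k)$, and $|W(H)|=O(k)$ for every atom.

Let $W^*(H)$ be the union of the sets $W(H')$ over the proper ancestors $H'$ of $H$, and put $G_H=G[U]-W^*(H)$. A connected set $R\subseteq V(G_H)$ *hangs on* a set $Y\subseteq V(H)$ if it meets $Y$ and avoids $N_H(Y)$.

**Lemma 7.** *The following hold for every atom $H$.*

*(a) $G_H-\partial H$ contains a subdivision of $H-\partial H$ with branch vertices $V(H)\setminus\partial H$.*

*(b) Every edge of $G_H$ inside $V(H)$ is an edge of $H$. Every component of $G_H-V(H)$ has at most two neighbors in $V(H)$, and they form a clique of $H$. Consequently, the vertices of $H$ on a path of $G_H$, taken in order, form a path of $H$, called its* projection.

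*(c) If $R$ hangs on $Y$, then $R\cap V(H)\subseteq Y$. Sets that hang on disjoint non-adjacent sets are disjoint.*

*Proof.* Parts (a) and (b) are trivial for $H_0$. Assume them for $H$, and let $A=A_D$ be a child. Part (a) for $A$ follows by composing with the subdivision of Lemma 5(b). The statement on edges holds because $A$ contains $H[V(A)]$.

Let $O$ be a component of $G_A-V(A)$. If $O$ avoids $V(H)$, then it lies in a component of $G_H-V(H)$, and we use induction. Otherwise, by projection, $O\cap V(H)$ lies in one component $O'$ of $H-W(H)-V(A)$, and the neighbors of $O$ in $V(A)$ lie in $N_H(O')$. Either $O'$ is a child of $D$, or it is disjoint from $D$ and these neighbors lie in $\partial D$. This proves (b).

By projection, a connected subset of $G_H$ meets $V(H)$ in a set that is connected in $H$. For (c), apply this to $R$, and to the union of two intersecting sets. □

The *territory* $T(A)$ of a non-root atom $A$ is the component of $G_A-\partial A$ that contains the vertices owned by $A$. It is well defined by Lemmas 5(a) and 7(a), and
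$$N(T(A))\subseteq B\cup W^*(A)\cup\partial A. \tag{1}$$
If $A_D$ is a child of $H$, then $T(A_D)$ hangs on $D$. By Lemma 7(a), the graph $H-W(H)$ has no path on $k$ vertices. Lemmas 6 and 7(c) therefore show that each vertex lies in the territories of at most $k^2+1$ children of $H$.

### 4.3 Hubs and Pockets

Fix a 3-connected atom $H$ and put $C=C_H$. Fix integers $\mu\ge4$, $K\ge\max\{2,\lambda(H)/\mu\}$ and $d\ge0$. A path is *long* if it has length at least $\mu/2$.

Let $\mathcal D$ consist of the $\mu$-big nodes of $H-W(H)$ that have exactly $d$ proper ancestors that are $\mu$-big. Its members are pairwise disjoint and non-adjacent. By Fact 3 and Lemma 6, it is empty unless $d<10K$.

**Lemma 8.** *The decoder can compute a set $S$ of $K^{O(1)}$ vertices of $H$, called* hubs, *with $\partial H\subseteq S$. For each $D\in\mathcal D$ it can also compute pairwise disjoint, non-adjacent subsets of $D\setminus S$, called* pockets. *They have the following properties.*

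*(a) Each pocket $Y\subseteq D$ has at most one neighbor in $H$ outside $S\cup\partial D$.*

*(b) Let $J$ be a block of $H[D]$ that contains a cycle of length at least $\mu$. The decoder can compute a set $\Gamma$ with $|\Gamma|\le1$ such that every own vertex of $D$ in $V(J)\setminus(S\cup\Gamma)$ lies in a pocket $Y$ with $N_H(Y)\subseteq S\cup\partial D\cup\Gamma$.*

*Proof.* Take a maximal family of long ears of $C$ that have pairwise distinct ends and whose interiors lie in distinct members of $\mathcal D$. By Lemma 2, it has at most $(5K)^4$ ears. Call the members containing their interiors *exceptional*.

Let $D$ be exceptional. By Lemma 5(b), $\beta(D)$ lies in a block of $H-W(H)$ that has a cycle of length at least $\mu$. Suppose that $r\ge2$ disjoint paths join $C$ to this block. Two of them start on an arc of $C$ of length at most $\lambda(H)/r$. By Fact 1 they extend to a long ear, which can replace this arc. Since $C$ is a longest cycle, $r\le2K$. By Menger's theorem, at most $2K$ vertices separate $V(C)$ from the own vertices of $D$ in $H[D\cup V(C)]$.

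Let $S$ consist of these separators, the ends of the chosen ears, and $\partial H$. For $D\in\mathcal D$, obtain $F_D$ from $H[(D\cup V(C))\setminus S]$ by adding two new vertices and making them, together with $V(C)\setminus S$, a clique. Let $M$ be the block of $F_D$ that contains this clique. The pockets of $D$ are the components of $F_D-V(M)$. Each has at most one neighbor in $M$, which gives (a).

For (b), suppose first that $D$ is exceptional. An own vertex outside $S$ then lies in a component of $F_D$ that avoids the clique. This component is a pocket, so we take $\Gamma=\emptyset$.

Otherwise $D\cap S=\emptyset$. If $J$ had two vertices in $M$, then $M$ would contain two disjoint paths from the clique to $J$, with no further vertices in either. They would start in $V(C)\setminus S$ and extend through $J$ to a long ear with interior in $D$. This contradicts the maximality of the family. So $J$ has at most one vertex in $M$, and the rest of $J$ is connected and lies in one pocket $Y$. Let $\Gamma$ be the set of neighbors of $Y$ in $M$. It contains any common vertex of $J$ and $M$. □

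Let $R\subseteq V(G_H)\setminus\partial H$. The *subcells* of $R$ are the components of $G[R]-N_H(Y)$ that meet $Y$, where $Y$ ranges over all pockets. By Lemma 7(c), they are pairwise disjoint, and each meets $V(H)$ only in its pocket. For a subcell $R'$ with pocket $Y$, put $\Pi(R')=N_H(Y)\setminus S$. Then
$$N(R')\subseteq N(R)\cup S\cup\Pi(R'),\qquad |\Pi(R')|\le3. \tag{2}$$

**Lemma 9.** *The subcells of $R$ have at most $K^{O(1)}\tau(R)$ traverses in total.*

*Proof.* We may assume $\tau(R)\ge1$. At most $2\tau(R)+2|S|$ edges of $P$ join a subcell to $N(R)\cup S$. So at most this many traverses have an end in $N(R)\cup S$.

Let $Q$ be any other traverse, of a subcell $R'$ with pocket $Y\subseteq D$. Its ends lie in $R\cap\Pi(R')$, so one of them lies in $\partial D$. Each $D$ thus accounts for at most four such traverses.

Moreover, $Q$ has an inner vertex in $Y$. Otherwise its interior lies in a component $O$ of $G[R]-V(H)$, and $O\subseteq R'$. Then $O$ is adjacent to both ends of $Q$ and to a vertex of $Y$, contrary to Lemma 7(b).

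Let $P_H$ be the union of the projections of the interiors of the traverses of $R$. It consists of at most $\tau(R)$ disjoint paths and avoids $\partial H$. Say that a subgraph of $H$ *enters* $D$ if it has an edge between $\partial D$ and $D$. We have shown that $P_H$ enters every $D$ that accounts for a traverse as above. It remains to count the entered members of $\mathcal D$.

Call the components of $P_H-V(C)$ *segments*. They are paths in $H-W(H)$. The following two bounds finish the proof.

*A segment enters at most $5K+2$ members.* If it enters $D$ and has no end in $D$, then it crosses $D$ exactly once, between the two vertices of $\partial D$. By Fact 1 and Lemma 5(b), this crossing can be replaced by a long one. Doing so for all such $D$ gives a path of $H$, so by Fact 3 there are at most $5K$ of them.

*At most $2\tau(R)+5(5K)^4$ segments enter a member.* At most $2\tau(R)$ segments contain an end of a path of $P_H$. Each other segment is the interior of an ear of $C$ contained in $P_H$. Suppose that $N$ of these ears enter members of $\mathcal D$, and choose for each such ear $Q$ a member $D(Q)$ that it enters.

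Two ears *conflict* if they share an end, or if one meets the member chosen for the other. Each ear shares an end with at most two others. Any other ear that meets $D(Q)$ contains a vertex of $\partial D(Q)$, since it either enters $D(Q)$ or also visits another member. As $Q$ uses one of these two vertices, there is at most one such ear. So there are at most $2N$ conflicts, and by Turán's theorem some $N/5$ ears are pairwise non-conflicting. By Lemma 2, it suffices to find a long ear inside $V(Q)\cup D(Q)$ for each of them.

Put $D=D(Q)$ and $\partial D=\{u,v\}$, where $Q$ has an edge from $u$ to $D$. The graph $H[D\cup\{u\}]$ contains a subdivision of the 2-connected graph $A_D-v$. This subdivision contains $u$ and a cycle $Z\subseteq H[D]$ of length at least $\mu$.

We claim that no vertex $w$ separates the ends of $Q$ from $Z$ in $Q\cup H[D\cup\{u\}]$. If $w\ne u$, then $u$ is still joined to an end along $Q$, and to $Z$ within the subdivision. If $w=u$, then the chosen neighbor of $u$ in $D$ is joined to an end along $Q$, and to $Z$ within $D$. Menger's theorem and Fact 1 now give the required ear. □

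## 5 Short Descriptions

In this section we prove Theorem 2. Section 5.1 describes sets that $P$ crosses many times. Sections 5.2 and 5.3 use this to describe the vertices of $P$.

### 5.1 Chains of Cells

A *profile* consists of integers $e_0>e_1>\dots>e_{h+1}\ge2$, with $e_0=\lfloor\log\lambda(H_0)\rfloor$, and integers $d_0,\dots,d_{h-1}$. For $j<h$ we put
$$\mu_j=2^{e_{j+2}},\qquad K_j=2^{e_j+1-e_{j+2}},$$
and require $0\le d_j<10K_j$. We have $\sum_j\log K_j\le2e_0+h=O(\log k)$. In particular, a profile can be described with $O(\log k)$ bits.

A profile determines a tree of *cells*, each with an associated atom. The only cell of level 0 is $U$, with atom $H_0$, and we put $\Pi(U)=B$.

Let $R$ be a cell of level $j<h$ with atom $H$. Apply Section 4.3 with $\mu_j,K_j,d_j$, obtaining a hub set $S$, and put $\Lambda(R)=S\cup\Pi(R)$. The children of $R$ are its subcells with pockets in those $D$ for which $\lfloor\log\lambda(A_D)\rfloor=e_{j+1}$. Such a child has atom $A_D$. It avoids $W(H)\cup\partial D$, so the construction can continue.

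Cells of the same level are disjoint, and cells of positive level are connected. By (2) and Lemmas 8 and 9, we can fix positive integers $\sigma_0=O(\log k)$ and $\sigma_j=O(\log K_j)$ for $j\ge1$ with the following properties.

1. For a cell $R$ of level $j<h$, the set $\Lambda(R)$ has at most $2^{\sigma_j}$ vertices and avoids the children of $R$.
2. For a cell $R$ of positive level, all but at most three vertices of $N(R)$ lie in the sets $\Lambda$ of its proper ancestors.
3. The children of a cell $R$ of level $j$ have at most $2^{\sigma_j}\tau(R)$ traverses in total.

Write $\sigma(j,i)=\sigma_j+\dots+\sigma_{i-1}$, so that $\sigma(0,h)=O(\log k)$.

**Lemma 10.** *Let $R_0,\dots,R_L$ be a path from the root in the tree of cells, with $\tau(R_i)\ge7$ for $1\le i\le L$. Given the profile, $R_L$ can be described with $O(\log k)$ bits.*

*Proof.* Assume $L\ge1$, and put $\tau_i=\tau(R_i)$. A vertex is *alive at time $i$* if it is an end of a traverse of $R_i$. The *birth* $b(x)$ of a vertex is the least $j<L$ with $x\in\Lambda(R_j)$, or $\infty$ if there is none.

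By Property 2, at most three vertices alive at a time $i\ge1$ have birth $i$ or later. By Property 1, a vertex $x$ that is alive at a time $i>b(x)$ is alive at all times in $(b(x),i]$.

Two distinct vertices $x,y$ alive at time $i\ge1$ are *tight* at that time if at most one free cell $R$ of level $i$ satisfies $\operatorname{val}(x,y;R)\ge\operatorname{val}(x,y;R_i)$. Lemma 3 and Property 3 give three facts.

- **(T1)** The two ends of a traverse of $R_i$ are tight.
- **(T2)** For any two traverses of $R_i$, the first ends are tight or the last ends are tight.
- **(T3)** Let $x,y$ be tight at time $i$, and let $j<i$. Sort the level-$i$ descendants of $R_j$ by decreasing $\operatorname{val}(x,y;\cdot)$. Then $R_i$ has position at most $1+2^{\sigma(j,i)}\tau_j$.

For (T2), if neither pair were tight, we could choose two distinct free cells that contradict Lemma 3(b). For (T3), at most $2^{\sigma(j,i)}\tau_j$ of the descendants are not free.

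We will use (T3) to jump from $R_j$ to $R_i$. For this the decoder must know $x$ and $y$. We therefore *name* a few vertices of each birth, and pass them to the decoder in advance.

**Choosing the names.** Let $\mathcal Q_L$ be any seven traverses of $R_L$. For $i=L-1,\dots,1$, let $\mathcal Q_i$ be a set of seven traverses of $R_i$ that includes those containing a member of $\mathcal Q_{i+1}$. Name every end $x$ of a member of $\mathcal Q_i$ with $b(x)<i$.

Such an $x$ is also an end of a member of $\mathcal Q_{b(x)+1}$. So we have named at most 14 vertices of each birth. At most six traverses of $R_i$ have an end of birth $i$ or later. By (T1), every time $i\ge1$ thus has a tight pair of named vertices born before $i$. Call it the *default pair*.

We choose further names at random. For each $j<L$, list the vertices of birth $j$ that are alive at time $j+1$, in non-increasing order of the last time they are alive. Name the $r$th vertex with probability $r^{-7/6}$, independently. The expected number of names of each birth is $O(1)$.

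Call a time $i\ge1$ *good* if it has a tight pair with the following properties, where $j$ is the later of its two births:

- $j<i$ and $\sigma(j,i)>\frac13\log\tau_i$;
- each of the two vertices is named or has birth $j$.

**Claim.** *If $\tau=\tau_i$ exceeds a suitable constant, then $i$ fails to be good with probability at most $\exp(-\Omega(\tau^{1/6}))$.*

To prove the claim, consider only vertices alive at time $i$. Call $x$ *old* if $b(x)<i$ and $\sigma(b(x),i)>\frac13\log\tau$. Since every $\sigma_j\ge1$, Property 1 shows that at most $\tau^{1/3}+3$ vertices are not old. Let $\mathcal T$ be the set of traverses of $R_i$ with two old ends. It omits at most $2\tau^{1/3}+6$ traverses.

If two old vertices of equal birth are tight, then $i$ is good. Assume that this does not happen. Let $E$ be the set of old vertices that are tight with an old vertex of later birth. It suffices that some vertex of $E$ is named.

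By (T1), every traverse in $\mathcal T$ has an end in $E$, so $|E|\ge|\mathcal T|/2\ge\tau/4$. Let $q$ be the number of distinct births in $E$, and let $n_j$ be the number of vertices of birth $j$ alive at time $i$.

Consider the traverses in $\mathcal T$ whose first end has birth $j$. No two of these first ends are tight. By (T2), the last ends are pairwise tight. Hence they have distinct births, and all but one of them lie in $E$. There are therefore at most $q+1$ such traverses. The same holds with first and last exchanged, so
$$n_j\le2(q+1)+4\tau^{1/3}+12.$$
It follows that
$$\sum_{x\in E}\frac1{n_{b(x)}}\ \ge\ \max\left\{\frac{\tau/4}{2q+4\tau^{1/3}+14},\ \frac{q^2}{2\tau}\right\}\ =\ \Omega(\tau^{1/3}).$$
For the second bound, take one vertex for each of the $q$ births, and use Cauchy–Schwarz with $\sum_j n_j\le2\tau$. The last estimate follows by comparing $q$ with $\tau^{2/3}$.

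A vertex $x\in E$ is among the first $n_{b(x)}$ vertices of its list. It is thus named with probability at least $n_{b(x)}^{-7/6}\ge(2\tau)^{-1/6}/n_{b(x)}$. These probabilities sum to $\Omega(\tau^{1/6})$, and independence proves the claim.

By the claim, the expected contribution of each time to $\sum_{i\text{ not good}}\log\tau_i$ is $O(1)$. Since $L\le\sigma(0,L)$, we can fix an outcome with
$$\sum_{x\text{ named}}\sigma_{b(x)}+\sum_{i\text{ not good}}\log\tau_i=O(\sigma(0,L)). \tag{3}$$

**The description.** Start at $i=L$. Choose a pair that witnesses that $i$ is good, or the default pair if $i$ is not good. Move to the later birth $j$ of this pair, and repeat until time 0. This partitions $[0,L]$ into *jumps* $[j,i]$, which the decoder performs in increasing order.

At the start of a jump the decoder knows $R_j$. It also holds a list of at most $4\tau_j$ vertices, containing every named vertex that is born before $j$ and alive at time $j$. The list is initially empty. We send the following data.

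1. The number $i-j$, in unary.
2. The two vertices of the pair. Each is given by its position in $\Lambda(R_j)$ or in the list.
3. The position in (T3), in a self-delimiting code. The decoder now knows $R_i$ and its ancestors.
4. For each $l$ with $j\le l<i$, the named vertices of birth $l$, by their positions in $\Lambda(R_l)$. They are added to the list.
5. A bit indicating whether more than half of the list is not alive at time $i$. If so, we send one bit per entry, and the decoder deletes the entries that are not alive.

At most $2\tau_i$ vertices are alive at time $i$, so the invariant is restored.

Items 4 and 5 cost $O(L+\sum_{x\text{ named}}\sigma_{b(x)})$ bits in total, since item 5 spends fewer than two bits per deleted vertex, apart from the indicator. Items 1–3 cost $O(\sigma(j,i)+\log\tau_j)$ bits for the jump $[j,i]$.

The terms $\sigma(j,i)$ sum to $\sigma(0,L)$, and $\log\tau_0\le\log k$. If $j\ge1$ is good, then $\log\tau_j\le3\sigma(j',j)$ for the preceding jump $[j',j]$. If it is not good, then $\log\tau_j$ occurs in (3). The total is $O(\log k)$. □

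### 5.2 Core Vertices

A non-root atom $A$ is *open* if its territory has a traverse with neither end in $\partial A$, and *closed* otherwise. A vertex of $U$ is a *core vertex* if all non-root atoms of its chain are open.

**Lemma 11.** *Every core vertex $u$ on $P$ can be described with $O(\log k)$ bits.*

*Proof.* Let $H_0,\dots,H_m$ be the chain of $u$. Given $H_j$, the open atom $H_{j+1}$ can be described with $O(\log k)$ bits. Indeed, by (1) we can apply Lemma 4(a) to the territories of the children of $H_j$, with $X_0=B\cup W^*(H_{j+1})$. Call this a *simple step*. Given $H_m$, we can select $u$ from $W(H_m)$ with $O(\log k)$ bits. This settles the case $m\le2$.

Otherwise put $h=m-2$, and let $e_j=\lfloor\log\lambda(H_j)\rfloor$ for $j\le m-1$. For $j<h$, let $D_j$ be the node of $H_j-W(H_j)$ with torso $H_{j+1}$. It is $\mu_j$-big, since $H_{j+1}-W(H_{j+1})$ contains a subdivision of $H_{j+2}$. Let $d_j$ be its number of $\mu_j$-big proper ancestors. These numbers form a profile, which we describe first.

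Take a longest path $R_0,\dots,R_L$ from the root in the tree of cells such that each $R_i$ contains $u$ and has atom $H_i$, and such that $\tau(R_i)\ge7$ for $i\ge1$. Describe $R_L$, and with it $H_L$, by Lemma 10. Then describe $H_{L+1}$ and $H_{L+2}$ by two simple steps. If $L=h$, the decoder knows $H_m$ and we are done.

Let $L<h$, and put $H=H_L$ and $D=D_L$. The graph $H[D]$ contains a subdivision of the 3-connected graph $H_{L+2}$. So $V(H_{L+2})$ lies in a unique block $J$ of $H[D]$. This block is known to the decoder, contains $u$, and has a cycle of length at least $\mu_L$. Let $S$ and $\Gamma$ be given by Lemma 8. If $u\in S\cup\Gamma$, we select it from this set.

Otherwise $u$ lies in a pocket, and hence in a child $R_{L+1}$ of $R_L$ with atom $H_{L+1}$. By the choice of $L$ we have $1\le\tau(R_{L+1})\le6$. Moreover,
$$N(R_{L+1})\subseteq N(R_L)\cup S\cup\partial D\cup\Gamma.$$
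The decoder knows the set on the right, and by Properties 1 and 2 it has $k^{O(1)}$ vertices. Lemma 4(a), applied to the children of $R_L$, describes $R_{L+1}$. Lemma 4(b) then describes $u$. □

### 5.3 The Remaining Vertices

**Lemma 12.** *Every vertex $v$ of $P$ in $U$ can be described with $O(\log k)$ bits.*

*Proof.* By trying all descriptions of Lemma 11, the decoder computes a set $X_0$ of $k^{O(1)}$ vertices that contains $B$ and all core vertices on $P$. Suppose that $v$ is not a core vertex. Then it lies in the territory of a closed atom. Choose such an atom $A$ with $T(A)$ inclusion-maximal.

We claim that every $x\in N(T(A))\cap U$ is a core vertex. Suppose instead that a closed atom $A'$ owns $x$. It suffices to show that $T(A)$ avoids $W^*(A')\cup\partial A'$. In that case the connected set $T(A)\cup\{x\}$ lies in $T(A')$, contrary to the choice of $A$.

Let $H_0,\dots,H_j=A$ be the path from the root atom to $A$. Let $H_i$ be the last of these atoms that owns $x$, so that $i<j$. If $A'$ is among $H_1,\dots,H_i$, then $W^*(A')\cup\partial A'\subseteq W^*(A)$ and we are done.

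Otherwise the chain of $x$ continues with a child $H'$ of $H_i$, and $A'$ is $H'$ or a descendant of it. In particular, $x\notin W^*(H')=W^*(H_{i+1})$. By (1) we then have $x\in V(H_{i+1})$, and hence $x\in\partial H_{i+1}$.

Let $D$ be the node with torso $H_{i+1}$. The node with torso $H'$ is a proper ancestor of $D$, so $V(H')\cap D=\emptyset$. The set $T(A)$ lies in $T(H_{i+1})$, which avoids $W^*(H')$ and meets $V(H_i)$ only in $D$. Therefore $T(A)$ avoids $W^*(H')\cup V(H')$, which contains $W^*(A')\cup\partial A'$. This proves the claim.

Every traverse of $T(A)$ has an end in $\partial A$, so $1\le\tau(T(A))\le4$. By the claim, all ends lie in $X_0$. An end in $\partial A$ is owned by the parent $H$ of $A$, so this end and the depth of $H$ determine $H$. Lemma 4(a), applied to the territories of the children of $H$, describes $T(A)$. Lemma 4(b) then describes $v$. □

The decoder does not depend on $P$, and there are $k^{O(1)}$ strings of length $O(\log k)$. The set $X$ of all vertices of $U$ that it outputs on these strings therefore satisfies Theorem 2. This also completes the proof of Theorem 1.

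## 6 Cycles of Exact Length

We now show that prescribing the exact length of a cycle restores hardness. The substance of the reduction is due to Koana and Kumabe [12, proof of Proposition 3.3]. From an $n$-vertex graph and an integer $k$, they construct in polynomial time a digraph and an integer $p\le20k^2\log n$. The graph has a $k$-clique if and only if the digraph has a directed path on $p$ vertices.

**Theorem 3.** CYCLE($k$) *is* WK[1]*-complete.*

*Proof.* Membership is noted in [8, Section 4.3]. For hardness, start with the digraph above, where we may assume $p\ge2$. Add a vertex with arcs to and from all others, and put $q=p+1$. The new digraph has a directed cycle on exactly $q$ vertices if and only if the old one has a directed path on $p$ vertices.

Replace each vertex $v$ by an undirected edge $v^-v^+$. Replace each arc $uv$ by an undirected path of length $q+1$ from $u^+$ to $v^-$. A cycle of the resulting graph consists of $x$ of the edges and $y$ of the paths, and $x\le y$ because the edges form a matching.

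Suppose that its length $x+y(q+1)$ equals $q(q+2)$. Then $y\le q$ and $x\equiv q\pmod{q+1}$, so $x=y=q$. Edges and paths therefore alternate, and the cycle corresponds to a directed cycle on $q$ vertices. The converse is immediate. This is a PPT from CLIQUE($k\log n$). □

## 7 Discussion

We have classified the path and cycle problems left open in [8]. Under the conjecture WK[1] ⊈ Turing-PK, the problem PATH($k$) lies in WK[1] without being complete for it. Adding colors [8] or directions [6, 12] makes it hard, and so does asking for a cycle of exact length. The conjecture itself is not affected by our results.

Some questions remain. We have not optimized the exponent in Theorem 2, and it would be interesting to know the smallest possible value. Our kernel is adaptive, and we do not know whether its queries can be chosen in advance. Finally, Theorem 2 allows arbitrary generic positive weights, which suggests looking for similar sparsifiers for other subgraphs that can be reconnected as in Lemma 3.

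## References

1. H. L. Bodlaender, R. G. Downey, M. R. Fellows, D. Hermelin. On problems without polynomial kernels. *J. Comput. Syst. Sci.* 75 (2009).
2. H. L. Bodlaender, B. M. P. Jansen, S. Kratsch. Kernel bounds for path and cycle problems. *Theor. Comput. Sci.* 511 (2013).
3. J. A. Bondy, S. C. Locke. Relative lengths of paths and cycles in 3-connected graphs. *Discrete Math.* 33 (1981).
4. V. Chvátal, P. Erdős. A note on Hamiltonian circuits. *Discrete Math.* 2 (1972).
5. G. A. Dirac. Some theorems on abstract graphs. *Proc. London Math. Soc.* (3) 2 (1952).
6. A. E S, D. Lokshtanov, S. Saurabh, J. Xue. After ETH: Subexponential parameterized algorithms for undirected paths and cycles. arXiv:2612.13406 (2026).
7. L. Fortnow, R. Santhanam. Infeasibility of instance compression and succinct PCPs for NP. *J. Comput. Syst. Sci.* 77 (2011).
8. D. Hermelin, S. Kratsch, K. Sołtys, M. Wahlström, X. Wu. Hierarchies of inefficient kernelizability. arXiv preprint (2011), whose numbering we use. Journal version: A completeness theory for polynomial (Turing) kernelization. *Algorithmica* 71 (2015).
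9. B. M. P. Jansen. Turing kernelization for finding long paths and cycles in restricted graph classes. *J. Comput. Syst. Sci.* 85 (2017).
10. B. M. P. Jansen, D. Marx. Characterizing the easy-to-find subgraphs from the viewpoint of polynomial-time algorithms, kernels, and Turing kernels. *SODA* (2015).
11. B. M. P. Jansen, M. Pilipczuk, M. Wrochna. Turing kernelization for finding long paths in graph classes excluding a topological minor. *Algorithmica* 81 (2019).
12. T. Koana, S. Kumabe. On problems exactly as hard as FPT = W[1]. arXiv:2612.10657 (2026).
13. W. T. Tutte. *Connectivity in Graphs.* University of Toronto Press (1966).

## A Problem Zoo

The expression in brackets after a problem name is its parameter. All paths and cycles are simple.

CLIQUE:
**Input:** An undirected graph on $n$ vertices and an integer $k$.
**Task:** Determine whether some $k$ vertices are pairwise adjacent.

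CYCLE:
**Input:** An undirected graph and an integer $k$.
**Task:** Determine whether some cycle has length exactly $k$.

LONG CYCLE:
**Input:** An undirected graph and an integer $k$.
**Task:** Determine whether some cycle has length at least $k$.

LONG $(s,t)$-PATH:
**Input:** An undirected graph, distinct vertices $s$ and $t$, and an integer $k$.
**Task:** Determine whether some $s$–$t$ path has length at least $k$.

PATH:
**Input:** An undirected graph and an integer $k$.
**Task:** Determine whether some path has $k$ vertices.
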